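# On Solving Reachability in Grid and Planar Digraphs Using Chain Networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a digraph and two of its vertices, the reachability problem is to tell whether a directed path leads from the first to the second. A grid digraph has the points of a square grid as its vertices, and its edges may join only points at distance one.

For polynomial-time algorithms, the smallest known space bounds have been $O(n^{1/4+\epsilon})$ for grid digraphs (Jain and Tewari) and $\tilde O(n^{1/2})$ for planar digraphs (Asano, Kirkpatrick, Nakagawa and Watanabe).

We give a deterministic polynomial-time algorithm that uses $O(\log^2 n)$ space on every $n$-vertex planar digraph, and in particular on every grid digraph. Directed planar reachability therefore lies in $\mathsf{SC}$. The algorithm works with a representation that we call a chain network. We show that a chain network can be shrunk by a constant factor so that each query to the new network takes a constant number of queries to the old one.

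## 1 Introduction

Deciding whether a digraph has a path from a vertex $s$ to a vertex $t$ is the standard complete problem for $\mathsf{NL}$. Graph search solves it in linear time but needs about linear space. Savitch's algorithm needs only $O(\log^2 n)$ space but takes $n^{O(\log n)}$ time [20]. It is open whether the problem lies in $\mathsf{SC}$, the class of problems solvable in polynomial time and polylogarithmic space at once. Even polynomial time with $O(n^{1-\epsilon})$ space, which Wigderson asked for [25], is open. The best polynomial-time algorithm, due to Barnes et al., uses $n/2^{\Theta(\sqrt{\log n})}$ space [7].

More is known for restricted inputs, and all space bounds below are for polynomial time. Undirected reachability takes logarithmic space [19]. For planar digraphs, Imai et al. obtained $O(n^{1/2+\epsilon})$ space [12], and Asano et al. reduced this to $\tilde O(n^{1/2})$ [5]. Chakraborty et al. treated digraphs of higher genus and digraphs with excluded minors [8]. Space $O(n^\epsilon)$ is known for layered planar digraphs [9] and for surface-embedded acyclic digraphs with few sources and small genus [21].

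For grid digraphs, Asano and Doerr obtained $O(n^{1/2+\epsilon})$ space [4], and Ashida and Nakagawa obtained $\tilde O(n^{1/3})$ [6]. Jain and Tewari introduced pseudoseparators and reached $O(n^{1/4+\epsilon})$ [13], the best bound we are aware of. We replace all these powers of $n$ for planar and grid digraphs by Savitch's space bound.

**Theorem 1.1 (Main Theorem).** *There is a deterministic algorithm that decides reachability in $n$-vertex planar digraphs, and hence in $n$-vertex grid digraphs, in polynomial time and $O(\log^2 n)$ space.*

The algorithms of [6, 13] pass to an auxiliary digraph and then store a separator-like subset of it. We store no separator. We represent the input as a *chain network*. This is a plane graph in which a vertex stands for a directed path, and an edge stands for a monotone map between two such paths. We prove that any part of the network that is attached to the rest by $b$ edges can be replaced by one with $O(b)$ vertices. We then make this replacement in many parts of constant size at once, which removes a constant fraction of the vertices. After $O(\log n)$ rounds the network has constant size.

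The intermediate networks are never written down. A query to one of them is answered by a constant number of queries to the previous one. This gives polynomial time, with $O(\log n)$ space for each round.

Several ideas come from earlier work.

- Thorup's reachability oracle records one position on each directed path of a separator [24]. Jain and Tewari likewise record only the closest reached edge that crosses a pseudoseparator edge [13]. Our ordering condition is a form of their crossing property.
- Replacing pieces of a planar digraph by small substitutes goes back to Subramanian [22]. Ordinary planar substitutes may need quadratically many vertices [11, 14], which is why our vertices stand for whole paths.
- Our size bound uses a discrete form of the Poincaré index formula, as in Glass [10].
- Running $O(\log n)$ rounds of constant overhead is the plan of Reingold's algorithm [19]. We break symmetry by pairwise independence, following Luby [17], and we search for and store one seed per round, following Nisan [18].

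Section 2 fixes notation. Section 3 defines chain networks and gives their basic properties. Section 4 shows how to compress a part of a network. Section 5 gives the algorithm for chain networks and its analysis. Section 6 derives Theorem 1.1 and extends it to other classes of digraphs.

## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$. The input is read-only, and space is counted in bits of work tape. A *grid digraph* has vertex set $\{0,\dots,m\}^2$, and each of its edges joins two points at distance one. Grid digraphs are planar.

Graphs may have loops and parallel edges. A *plane graph* is given by the counterclockwise order of the edge ends around each vertex. We regard each connected component as drawn on its own sphere, and we identify a face with its boundary walk. A *corner* is the gap between two consecutive edge ends at a vertex, so a vertex of degree $d$ has $d$ corners.

Consider a graph with $V$ vertices, $E$ edges and $C$ components. Its *cycle rank* is $E-V+C$. If it is plane and has no isolated vertex, then by Euler's formula it has $E-V+2C$ faces.

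We use two known results. The first combines the reduction of Allender et al. [1, 2] with logspace planar embedding [3, 19].

**Lemma 2.1.** *A logspace algorithm turns a planar digraph $G$ with vertices $s,t$ into a plane digraph $G'$ with distinct vertices $s',t'$ on a common face, such that $s$ reaches $t$ in $G$ if and only if $s'$ reaches $t'$ in $G'$.*

**Lemma 2.2 (Lipton and Tarjan [16]).** *For every $\eta>0$ there is an integer $R$ such that every planar graph with $N$ vertices has a set of at most $\eta N$ vertices whose removal leaves components with at most $R$ vertices each.*

A *map from $[p]$ to $[q]$* is a nondecreasing function $\phi:\{0,\dots,p\}\to\{0,\dots,q\}$ with $\phi(0)=0$. The number $0$ will mean "nothing is reached". The *inverse* of $\phi$ is
$$\phi^{-1}(y)=\min\{x:\phi(x)\ge y\},$$
with the value $\infty$ if there is no such $x$. A map is *null* if it is identically $0$. A non-null map has a *tail range* and a *head range*:
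$$T(\phi)=\big[\phi^{-1}(1),\ \phi^{-1}(\phi(p))\big],\qquad H(\phi)=\big[\phi(\phi^{-1}(1)),\ \phi(p)\big].$$
Thus $\phi$ is zero below $T(\phi)$ and constant from the end of $T(\phi)$ on. The head range is the smallest interval containing the nonzero values of $\phi$. It follows that, when $\psi\circ\phi$ is not null,
$$T(\psi\circ\phi)\subseteq T(\phi),\qquad H(\psi\circ\phi)\subseteq H(\psi). \tag{1}$$
Also, the tail range of the pointwise maximum $\max(\phi,\psi)$ lies in the smallest interval containing $T(\phi)$ and $T(\psi)$. The same holds for head ranges.

## 3 Chain networks

A chain should be pictured as a directed path that runs from right to left. Wires enter it from below and leave it above, without crossing one another.

```
                out-wires, left to right
                  ^     ^           ^
   left link ---  1 <-- 2 <-- ... <-- k  --- right link
                  ^     ^           ^
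                in-wires, left to right
```

**Definition 3.1.** A *chain network* $\mathcal N$ is a plane graph with the following structure.

1. Each vertex $v$ is a *chain* or a *hub*. It has a *size* $k_v\ge1$, and its *values* are $1,\dots,k_v$. Hubs have size $1$.
2. Each edge is a *wire* or a *link*. A wire $e$ is directed from a vertex $u$ to a vertex $v$ and carries a map $\phi_e$ from $[k_u]$ to $[k_v]$. We write $T(e)$ and $H(e)$ for its ranges. A link is undirected and joins a chain to a hub.
3. In counterclockwise order, a chain has its in-wires listed from left to right, at most one *right link*, its out-wires listed from right to left, and at most one *left link*. The order around a hub is arbitrary.
4. (*Ordering condition.*) If $e$ is to the left of $e'$ among the non-null in-wires of a chain, then $\max H(e)\le\min H(e')$. If $e$ is to the left of $e'$ among its non-null out-wires, then $\max T(e)\le\min T(e')$.
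5. There are two distinguished chains $s\ne t$ of size $1$, and there is a wire from $t$ to $s$.

The network is *basic* if it has no hubs, no links and no vertex of degree more than $3$.

A link at a chain $v$ ties the hub to an end of $v$. Formally, it stands for two wires, which we call its *directions*.

- For a right link, the direction into $v$ maps $1$ to $k_v$. The direction out of $v$ maps $k_v$ to $1$ and smaller values to $0$.
- For a left link, the direction into $v$ maps $1$ to $1$. The direction out of $v$ maps every value to $1$.

The *incoming* and *outgoing* edges of a vertex are its wires together with these directions. At a chain, the directions of a left link count as leftmost and those of a right link as rightmost. Their ranges at $v$ are $\{1\}$ and $\{k_v\}$ respectively, so the ordering condition extends to them automatically.

A network describes an ordinary digraph $D(\mathcal N)$. Its vertices are the pairs $(v,x)$ with $x\in[k_v]$. It has *descending arcs* $(v,x)\to(v,x-1)$ for $x\ge2$. For every wire or direction $e$ from $u$ to $v$, it has the arcs $(u,x)\to(v,y)$ with $1\le y\le\phi_e(x)$. The *answer* of $\mathcal N$ is whether $(s,1)$ reaches $(t,1)$ in $D(\mathcal N)$.

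We call a modification *sound* if it produces a chain network with the same answer.

### 3.1 Properties of chain networks

The first lemma says that edges further to the right dominate those further to the left.

**Lemma 3.2.** *Let $v$ be a chain.*

*(a) If $e$ is to the left of $e'$ among the incoming edges of $v$ and $\phi_{e'}(x)\neq0$, then $\phi_{e'}(x)\ge\phi_e(y)$ for every $y$.*

*(b) If $e$ is to the left of $e'$ among the outgoing edges of $v$ and $\phi_{e'}(x)\ne0$, then $\phi_e(x)=\phi_e(k_v)$.*

*Proof.* Both claims are trivial if $e$ is null. Otherwise, in (a) we have $\phi_{e'}(x)\ge\min H(e')\ge\max H(e)$. In (b) we have $x\ge\min T(e')\ge\max T(e)$. ∎

The *mirror* of $\mathcal N$ has the same plane graph. It reverses every wire, renumbers each value $x$ of $v$ as $k_v+1-x$, and exchanges $s$ with $t$. A wire $e$ from $u$ to $v$ receives the map
$$k_v+1-y\ \mapsto\ k_u+1-\phi_e^{-1}(y),$$
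where the right side is read as $0$ if the inverse is $\infty$.

**Lemma 3.3.** *The mirror of $\mathcal N$ is a chain network with the same answer. Mirroring exchanges incoming with outgoing edges, and left with right.*

*Proof.* We have $y\le\phi_e(x)$ if and only if $x\ge\phi_e^{-1}(y)$. Hence the digraph of the mirror is the reverse of $D(\mathcal N)$, up to the renumbering. Old out-wires read from right to left become new in-wires read from left to right, and similarly for in-wires and links. Tail ranges become head ranges and conversely. The order of the wires and the order of the values are both reversed, so the ordering condition is preserved. ∎

Every sound modification therefore has a sound mirror version.

The ordering condition survives when we delete a wire or shrink a range. It also survives when we replace two neighbouring wires by one whose range lies in the interval spanned by theirs. By (1), if we compose the map of a wire with another map at one end of the wire, we need not check the condition at the other end. We use these facts throughout.

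**Lemma 3.4.** *Let $K$ be a set of non-isolated vertices other than $s$ and $t$. Suppose that $E$ edges meet $K$, that none of them is a null wire, and that no link leaves $K$. Then $K$ can be soundly replaced by at most $4E$ chains, each with degree at most $3$ and no links.*

*Proof.* Replace each link by its two directions, drawn side by side. The degrees in $K$ now sum to at most $4E$.

Replace a hub of degree $d$ by a directed cycle of $d$ chains of size $1$, with maps $1\mapsto1$. Attach one wire end of the hub to each of them, in order. All ranges at these chains are $\{1\}$.

A chain $v$ of degree at least $4$ has two neighbouring in-wires or two neighbouring out-wires. By Lemma 3.3, assume they are in-wires $e$ and $e'$, with $e$ on the left. Redirect both to a new chain whose values are a copy of the interval $[\min H(e),\max H(e')]$. Join the new chain to $v$ by a wire carrying the inclusion map. This is sound, and it lowers the degree of $v$ by one. Repeat until $v$ has degree $3$.

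In both cases a vertex of degree $d$ becomes at most $d$ chains. ∎

## 4 Compressing a cluster

Let $\mathcal N$ be a basic network. A *cluster* is a set $K$ of vertices other than $s$ and $t$. Let $b(K)$ be the number of wires with exactly one end in $K$. In this section we replace $K$ by $O(b(K))$ vertices. Hubs and links appear only in the intermediate stages.

The *picture* of $K$ is the plane graph formed by $K$ and the wires that meet it. Each wire end outside $K$ is attached to its own new vertex of degree one, called a *terminal*. We modify the picture and make the same modifications in $\mathcal N$. When a wire is deleted, any terminal on it is deleted too. The words chain and hub refer below only to non-terminal vertices of the picture. A face of the picture is *inner* if it contains no terminal. An inner face is also a face of the whole network.

We give a direction to both sides of every edge. The sides of a wire have the direction of the wire. A link has a lower side, which at its chain faces the position of the in-wires, and an upper side. We direct the lower side towards the hub and the upper side towards the chain.

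**Definition 4.1.** A corner is a *cusp* if its two sides both point towards its vertex or both point away from it. Otherwise it is *smooth*. We write $c(F)$ for the number of cusps of a face $F$.

The *word* of a hub $h$ is the cyclic word obtained by going counterclockwise around $h$. We write I for an in-wire, O for an out-wire, OI for a right link of a chain, and IO for a left link. We write $a(h)$ for the number of changes of letter in this word.

The letters record the directions of the sides at $h$. The numbers $c(F)$ and $a(h)$ are even, and mirroring preserves them.

The plan is to remove sources, sinks, faces without cusps, and most faces with two cusps. Euler's formula will then show that little is left.

### 4.1 The reduction rules

We repeatedly apply the first of the following rules that is applicable.

1. Delete a null wire.
2. Suppose a chain $v$ has two links, and either $k_v=1$ or both links go to the same hub. Collapse $v$ to one value, so that an in-wire $e$ gets the map $\min(\phi_e,1)$ and an out-wire $e$ gets $1\mapsto\phi_e(k_v)$. Contract both links, deleting the second if it has become a loop. The result is a hub.
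3. Suppose a chain has no in-wire. If it has a right link, replace that link by its direction into the chain. Otherwise, if it has a left link, do the same with the left link. If it has no link, delete it with its wires. Use the mirror rule for a chain with no out-wire. Delete any hub with $a(h)=0$, together with its wires.
4. Suppose a hub $h$ has $a(h)=2$. Contract its links and make the result a chain, as described in Lemma 4.2.
5. Suppose a chain has no links, exactly one in-wire and exactly one out-wire, and these are distinct. Replace the chain and the two wires by one wire carrying the composed map.
6. Suppose an inner face has two corners at one vertex $v$. These corners divide the edge ends at $v$ into two groups. Split $v$ into two copies, one for each group.
7. Suppose an inner face has no cusp. Apply Lemma 4.4.
8. Suppose an inner face has exactly two cusps, no link, and no smooth corner at a hub. Apply Lemma 4.5.

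**Lemma 4.2.** *Rules 1–5 are sound.*

*Proof.* A null wire contributes no arcs. In Rule 2, all the values that are identified were mutually reachable. In Rule 5, reachability through the removed chain is given by the composed map, and (1) gives the ordering condition.

For Rule 3, take a chain $v$ with no in-wire. Suppose it has a right link. If it also has a left link, then $k_v\ge2$, since Rule 2 does not apply. So $(v,k_v)$ can be entered only from the hub of the right link, and the arc back to that hub is on no shortest path. If $v$ has only a left link, then all of $v$ can be entered only from that hub, and the same argument applies. If $v$ has no link, it cannot be entered at all. A hub with $a(h)=0$ cannot be entered or cannot be left.

In Rule 4, the word of $h$ consists of one block of I's and one block of O's. A link occupies a change of letter. So $h$ meets at most one right link, of a chain $v$, and at most one left link, of a chain $w$. We have $v\ne w$ because Rule 2 does not apply. Treat a missing $v$ or $w$ as a chain of size $1$ with no other edges.

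Identify $(v,k_v)$, $(h,1)$ and $(w,1)$, which are mutually reachable. This gives a chain of size $k_v+k_w-1$, in which value $y$ of $w$ has become $k_v+y-1$. In-wires land on the same values as before. An out-wire of $v$ or $h$ treats all values above $k_v$ as it treats $k_v$. An out-wire of $h$ or $w$ is zero below $k_v$.

After the contraction, the in-wires from left to right are those of $v$, then those of $h$, then those of $w$. The same holds for out-wires. Their ranges lie in $[1,k_v]$, $\{k_v\}$ and $[k_v,k_v+k_w-1]$ respectively, so the ordering condition holds. A left link of $v$ and a right link of $w$ stay at the two ends. ∎

**Lemma 4.3.** *Rule 6 is sound, and it puts the two copies of $v$ in different components.*

*Proof.* Draw a closed curve through the face from one of the two corners to the other, meeting the graph only at $v$. It separates the two groups of edges, both in the picture and in the network. This proves the second claim.

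Splitting $v$ cannot create a path from $s$ to $t$. We show that it does not destroy all such paths. Since $s$ and $t$ are adjacent, they lie in one component after the split. Choose a copy of $v$ outside that component. Call its edges *far*, and call the other edges of $v$ *near*.

Consider a path from $s$ to $t$ before the split. Suppose it enters $v$ by a near edge $e$, then uses some far edges, and next leaves $v$ by a near edge $g$. We show that the excursion can be skipped. This is clear if $v$ is a hub, so let $v$ be a chain.

Let $x=\phi_e(y)$, where $y$ is the value from which the path takes $e$. Let $g'$ be the first far edge by which the path leaves $v$. Let $e'$ be the last far edge by which it returns.

- If $e'$ is to the left of $e$, then by Lemma 3.2(a) the path returns at a value at most $x$. We can descend to that value directly.
- If $g'$ is to the right of $g$, then $\phi_{g'}(x)\ne0$. By Lemma 3.2(b) we have $\phi_g(x)=\phi_g(k_v)$, so we can leave by $g$ directly.

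If $e$ and $g$ are directions of one link, or $e'$ and $g'$ are, then one of these two cases holds. In any remaining case, $e,e',g,g'$ would be four distinct edge ends in this counterclockwise order. That is impossible, because the near edge ends are consecutive. ∎

Suppose now that Rules 1–6 do not apply. Then every chain has an in-wire and an out-wire, and every hub has $a(h)\ge4$. Every inner face is bounded by a simple cycle, possibly of length one or two.

**Lemma 4.4.** *Suppose Rules 1–6 do not apply, and let $F$ be an inner face with no cusp. There is a sound modification that does not increase the number of edges, and that either lowers the cycle rank of the picture or replaces a link by a wire.*

*Proof.* The sides of $F$ are directed consistently. By Lemma 3.3, assume that $F$ lies to their right. Let the vertices of $F$ be $v_1,\dots,v_m$, with indices taken modulo $m$. Let $e_i$ lead from $v_{i-1}$ to $v_i$ along $F$. It is a wire or one direction of a right link. We call $e_i$ a *step* and write $\phi_i$ for its map.

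The *entries* and *exits* of $v_i$ are its incoming and outgoing edges that come from wires and links not on $F$. If $v_i$ is a chain, let $\mu_i$ be the largest value produced by an entry, or $0$ if there is no entry. If $v_i$ is a hub, let $\mu_i=1$.

At a chain $v_i$, all entries are to the left of $e_i$, and all exits are to the left of $e_{i+1}$. Lemma 3.2 gives the following two facts, which hold trivially at hubs.

- **(A)** If $\phi_i(x)\ne0$, then $\phi_i(x)\ge\mu_i$.
- **(B)** If $\phi_{i+1}(x)\ne0$, then $\phi_g(x)=\phi_g(k_{v_i})$ for every exit $g$ of $v_i$.

The *run* of $x$ from $v_i$ applies $\phi_{i+1},\phi_{i+2},\dots$ in turn. It *traverses* a step if the result of that step is nonzero. A value is *hot* if its run never reaches $0$. Any value of $v_i$ above a hot value is hot.

Call $v_i$ a *head* if $\mu_i$ is a hot value. By (A) and monotonicity, this holds exactly when the run of $\mu_i$ traverses $m$ steps.

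**Case 1: there is no head.** Choose $j$ so that the run of $\mu_j$ traverses as many steps as possible. No run of any $\mu_i$ traverses $e_j$. Otherwise, by (A), it would arrive with a value at least $\mu_j$ and would be longer than the run of $\mu_j$.

We claim that a shortest path from $s$ to $t$ uses no arc of $e_j$. Suppose it does. Take the longest subpath that ends with that arc and consists of descending arcs and arcs of steps. Let it start at $(v_i,x)$. Since $s$ is not on $F$, some arc precedes it.

If $v_i$ is a hub, or the preceding arc belongs to an entry, then $x\le\mu_i$. The run of $\mu_i$ then traverses $e_j$, a contradiction. Otherwise, $e_{i+1}$ is a direction of a link, and the preceding arc comes from the hub $v_{i+1}$ along that link. The first step of the subpath then returns to this hub, which is impossible on a shortest path.

So we may remove $e_j$. If it is a wire, we delete it, and the cycle rank drops. If it is a direction of a link, we replace the link by its opposite direction.

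**Case 2: there is a head, and $F$ contains a link.** Follow the run from a head once around $F$, and then descend to its starting value. This is a closed walk in $D(\mathcal N)$ that uses only steps and descending arcs. It passes through the hub of the link and through the top value of the link's chain. Hence the direction of the link that is not a step is redundant. Replace the link by the direction that is a step.

**Case 3: there is a head, and $F$ contains no link.** An endless run passes through every hub on $F$, so these hubs are all heads. By (A), a value is hot exactly when its run traverses the step into the next head. For each head $v_i$, let $\theta_i$ be its least hot value. Make the following changes.

- Place a new hub $z$ inside $F$.
- Delete the wire $e_i$ into every head $v_i$.
- If a head $v_i$ is a chain, reduce its size to $\theta_i$. Cap the maps of its in-wires at $\theta_i$, and restrict the maps of its out-wires. Join it to $z$ by a right link drawn inside $F$.
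- If a head is a hub, join it to $z$ by an edge inside $F$ and contract that edge.

The result is plane, and capping and restricting preserve the ordering condition. Before the contractions, we have added one vertex and as many edges as we deleted. The vertices of $F$ are still connected to each other and to $z$. So the cycle rank drops by one.

To compare answers, cut a path in either network into *visits* to $F$. A visit starts with an arc of an entry and ends with the next arc of an exit.

Suppose a visit starts at a value that is not hot. Then it meets only values that are not hot. It therefore uses no deleted wire, no removed value and no new link. Such visits are the same in the two networks.

Suppose instead that it starts at a hot value of $v_i$. That value is at most $\mu_i$, so $v_i$ is a head. In the old network, its run goes around $F$. By (B), every exit of every vertex of $F$ can then be taken with its largest output.

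The same is true in the new network. We reach $z$, and from $z$ we reach the value $\theta_j$ of every head $v_j$. We then follow the remaining steps up to the vertex before the next head. All values met in this way are hot, so (B) applies to them.

Capping only replaces a hot starting value by another hot value. Hence a path from $s$ to $t$ can be converted, visit by visit, in either direction. ∎

**Lemma 4.5.** *Suppose Rules 1–7 do not apply. Let $F$ be an inner face with exactly two cusps, no link, and no smooth corner at a hub. There is a sound modification that lowers both the number of edges and the cycle rank of the picture.*

*Proof.* The boundary of $F$ consists of two directed paths of wires, a left one and a right one, from a vertex $u$ to a vertex $v$. They are disjoint except at their ends, and their internal vertices are chains. We shorten the two paths by a sequence of sound moves. If a wire on $F$ ever becomes null, we delete it and stop.

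Suppose the left path has an internal vertex. Let $e$ from $u$ to $l$ be its first wire, and let $e'$ from $u$ to $r$ be the first wire of the right path. Then $e$ is the rightmost in-wire of $l$, and $l$ has no right link.

Put $\tau=\phi_e(k_u)$ and $[\alpha,\omega]=H(e')$. By Lemma 3.2(a), no value of $l$ above $\tau$ can be entered from outside $l$. We perform the following *slide*.

- Give $l$ the size $\tau+\omega-\alpha+1$. Its first $\tau$ values are the old ones, and the rest are a copy of $[\alpha,\omega]$.
- Give each old out-wire $g$ of $l$ the map $y\mapsto\phi_g(\min(y,\tau))$.
- Give $e$ the map
$$x\mapsto\begin{cases}\tau+\phi_{e'}(x)-\alpha+1&\text{if }\phi_{e'}(x)\neq0,\\ \phi_e(x)&\text{otherwise.}\end{cases}$$
- Move the tail of $e'$ along $e$, inside $F$, so that $e'$ becomes the rightmost out-wire of $l$. Its new map sends $\tau+j$ to $\alpha+j-1$ for $j\ge1$, and it sends values up to $\tau$ to $0$.

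If $\phi_{e'}(x)\neq0$, then $\phi_e(x)=\tau$. This follows from Lemma 3.2(b) if $u$ is a chain, and it is trivial if $u$ is a hub. So through these two wires, $(u,x)$ reaches exactly the same old values of $l$ and $r$ as before. The new values of $l$ can be entered only through $e$. The answer is therefore unchanged.

We check the ordering condition.

- At $u$, the new tail range of $e$ lies in the interval spanned by the old $T(e)$ and $T(e')$.
- At $r$, the head range of $e'$ is unchanged.
- At $l$, the minimum of $H(e)$ has not decreased. The tail ranges of the old out-wires have not grown and lie in $[1,\tau]$, while the tail range of $e'$ lies above $\tau$.

The slide keeps the number of edges and the cycle rank. It moves the cusp from $u$ to $l$, shortens the left path by one wire, and keeps the length of the right path.

Repeat until the left path is a single wire. Then use the mirror slide at the other cusp until the right path is a single wire too. Now $F$ is bounded by two parallel wires that are neighbours at both ends. Replace them by one wire carrying the maximum of their maps. This is sound, and it removes an edge of a cycle. ∎

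### 4.2 The size and cost of a compressed cluster

**Lemma 4.6.** *The number of rule applications is bounded by a function of $|K|$.*

*Proof.* Associate with the picture the tuple
$$\Big(\text{cycle rank},\ \ \text{number of links},\ \ \sum_{\text{hubs }h}\deg h,\ \ \sum_{\text{vertices }v}(1+\deg(v)^2)\Big).$$
Every rule lowers this tuple in lexicographic order.

- Deletions and Rule 5 raise no coordinate and lower the last.
- Rule 2, and the replacement of a link by a wire, lower the second coordinate without raising the first.
- Rule 4 lowers the third without raising the first two.
- Rule 6 adds one vertex and one component. It keeps the first three coordinates and lowers the last.
- The remaining cases of Rules 7 and 8 lower the first.

No rule increases the number of edges, which starts at no more than $3|K|$. Only Rules 6 and 7 add a vertex, and they are applied only when no vertex is isolated. So there are never more than $6|K|+1$ vertices, and the tuple has a bounded number of possible values. ∎

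**Lemma 4.7.** *When no rule applies, the picture has at most $36\,b(K)$ edges.*

*Proof.* Put $b=b(K)$. Let the picture have $n_c$ chains, $n_h$ hubs, $b'\le b$ terminals, $E$ edges, $n_f$ faces and $C$ components. Let $\lambda(v)$ be the number of links at a vertex $v$.

A chain $v$ has $2+\lambda(v)$ smooth corners. A hub $h$ has $a(h)-\lambda(h)$. A terminal has none. Each link joins one chain to one hub, so the $\lambda$ terms cancel in the total. There are $2E$ corners in all, and hence
$$\sum_F c(F)=2E-2n_c-\sum_h a(h).$$
Euler's formula says that $n_c+n_h+b'-E+n_f=2C$. Together these give
$$\sum_F\Big(\frac{c(F)}2-1\Big)+\sum_h\Big(\frac{a(h)}2-1\Big)=b'-2C\le b. \tag{2}$$

Every face has a cusp. For an inner face this holds because Rule 7 does not apply, and any other face has a cusp at a terminal. So the first sum in (2) has no negative term. Every hub has $a(h)\ge4$. It follows that $n_h\le b$, that $\sum_h a(h)\le4b$, and that at most $b$ faces have four or more cusps.

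At most $b$ faces contain a terminal. Every face not yet counted is an inner face with two cusps. Since Rule 8 does not apply, it has a side of a link or a smooth corner at a hub. The number of such faces is at most
$$\sum_h\big(2\lambda(h)+a(h)-\lambda(h)\big)\le2\sum_h a(h)\le8b.$$
Thus $n_f\le10b$.

Every chain has degree at least $3$. Indeed, a chain of degree $2$ would allow Rule 5, or it would carry only a loop and allow Rule 7. Hence $n_c\le2E/3$, and
$$E\le n_c+n_h+b'+n_f\le\tfrac23E+12b.$$
This gives $E\le36b$. ∎

Let $\mathsf{Compress}(K)$ be the procedure that applies the rules until none applies and then applies Lemma 3.4. It breaks all ties in a fixed way, using only the picture and the names of its vertices.

We cannot afford to tabulate the maps, so we access a basic network through *queries*. The vertices have distinct binary names. A query may ask:

- whether a given name belongs to a vertex;
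- for the size of a vertex and its ordered lists of wires, with the other endpoint of each wire and its position there;
- for $\phi_e(x)$ or $\phi_e^{-1}(y)$, for a given wire $e$ and a given argument.

**Lemma 4.8.** *Fix $R$, and let $|K|\le R$. Suppose that all names and sizes have $O(w)$ bits. Using $O(1)$ queries, $O(w)$ space and $\mathrm{poly}(w)$ time, we can compute the graph and the sizes produced by $\mathsf{Compress}(K)$. Within the same bounds we can evaluate any new map or its inverse at a given argument. The largest size grows by at most a constant factor. All constants depend only on $R$.*

*Proof.* Call a map a *shift* if it is $0$ for $x<a$ and equals $\min(x,c)+d$ for $x\ge a$, where $a\le c$ and $d$ are integers. A shift is described by three numbers, and it and its inverse are easy to evaluate.

Every map introduced above is built from shifts and existing maps by composition and pointwise maximum. For example, after a slide the map of $e$ is $\max(\phi_e,\sigma\circ\phi_{e'})$, where $\sigma$ is the shift with $a=\alpha$, $c=\omega$ and $d=\tau-\alpha+1$. The mirror operations have the same form. This is because mirroring takes shifts to shifts, compositions to compositions in reverse order, and maxima to maxima.

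By Lemma 4.6, there are $O(1)$ rule applications. Each involves $O(1)$ wires and slides, and Lemma 3.4 adds $O(1)$ further operations. So we can store the picture, and represent each current map by a formula of constant size in shifts and original maps. Such a formula is evaluated with $O(1)$ queries. So is its inverse, by the identities
$$(\psi\circ\phi)^{-1}=\phi^{-1}\circ\psi^{-1},\qquad \max(\phi,\psi)^{-1}=\min(\phi^{-1},\psi^{-1}).$$

The procedure also has to test maps for being null, find their ranges, compute the numbers $\mu_i$, follow runs for at most $m$ steps, and compute the numbers $\theta_i$. The number $\theta_i$ is the inverse, at $1$, of the composition of the steps up to the next head. So each of these tasks takes $O(1)$ evaluations.

Finally, each operation at most doubles the largest size. ∎

The results of this section combine as follows.

**Theorem 4.9.** *Let $K$ be a cluster in a basic network. Then $\mathsf{Compress}(K)$ produces a basic network with the same answer, in which $K$ is replaced by at most $144\,b(K)$ vertices. It reads and changes only $K$ and the wires that meet $K$, apart from reading the names and sizes of their other endpoints. If $|K|$ is bounded, it can be carried out within the bounds of Lemma 4.8.*

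*Proof.* Soundness follows from Lemmas 4.2–4.5 and 3.4. Links are created only between vertices of the picture that are not terminals, and no null wire remains at the end, so Lemma 3.4 applies. With Lemma 4.7 it gives the bound $4\cdot36\,b(K)$. Vertices outside $K$ keep their sizes, and their degrees do not increase. ∎

## 5 Algorithm to solve reachability in a chain network

In this section the input is a basic network $\mathcal N_0$, given by queries. All its sizes are $1$, and its vertices are named by $w$-bit strings. We compute its answer in $2^{O(w)}$ time and $O(w^2)$ space.

### 5.1 Description of the algorithm ChainReach

Let $R$ be the constant of Lemma 2.2 for $\eta=1/2000$. A cluster $K$ is *good* if it is connected, $|K|\le R$, and $|K|>144\,b(K)$. By Theorem 4.9, compressing a good cluster lowers the number of vertices. Distances below are taken in the underlying undirected graph.

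Put $\Delta=3^{2R+1}$. This bounds the number of vertices within distance $2R$ of any vertex. Fix an integer $q$ such that $p=2^{-q}\le1/(2\Delta)$.

A *seed* is a pair $\xi=(A,u)$ with $A\in\mathbb F_2^{q\times w}$ and $u\in\mathbb F_2^q$. It *marks* the vertex named $v$ if $Av+u=0$. A seed has $O(w)$ bits. Under a uniformly random seed, each vertex is marked with probability $p$, and these events are pairwise independent.

A vertex is a *leader* if it is marked, it lies in some good cluster, and no other marked vertex is within distance $2R$ of it. Each leader selects the lexicographically first good cluster that contains it.

The network $\mathsf{Shrink}(\mathcal N,\xi)$ is obtained by compressing all the selected clusters. The new vertices of each cluster take the smallest names of the vertices they replace. There are enough names because the cluster is good.

**Algorithm $\mathsf{ChainReach}(\mathcal N_0)$**

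1. Set $i=0$.
2. While $\mathcal N_i$ has more than $4000$ vertices:
   - For every seed $\xi$, count the vertices of $\mathsf{Shrink}(\mathcal N_i,\xi)$ by querying every name.
   - Store a seed $\xi_{i+1}$ that gives the smallest count.
   - Define $\mathcal N_{i+1}=\mathsf{Shrink}(\mathcal N_i,\xi_{i+1})$, and increase $i$ by one.
3. In the final network, set $\rho(s)=1$, and set $\rho(v)=0$ for all other vertices $v$.
4. While some wire $e$ from $u$ to $v$ has $\phi_e(\rho(u))>\rho(v)$, set $\rho(v)=\phi_e(\rho(u))$.
5. Accept if and only if $\rho(t)=1$.

The networks $\mathcal N_i$ are not stored. A query to $\mathcal N_{i+1}$ is answered from the seed $\xi_{i+1}$ and recursive queries to $\mathcal N_i$.

### 5.2 Proof of correctness of ChainReach

**Lemma 5.1.** *For every basic network $\mathcal N$ and every seed $\xi$, the network $\mathsf{Shrink}(\mathcal N,\xi)$ is basic and has the same answer as $\mathcal N$. If names and sizes have $O(w)$ bits, a query to it can be answered with $O(1)$ queries to $\mathcal N$, using $O(w)$ additional space and $\mathrm{poly}(w)$ additional time. Its largest size is at most a constant times that of $\mathcal N$.*

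*Proof.* A selected cluster lies within distance $R-1$ of its leader, and distinct leaders are more than $2R$ apart. So the selected clusters are disjoint, and no wire joins two of them. Their compressions do not affect one another. We may regard them as performed one after another, and Theorem 4.9 gives the first claim and the bound on sizes.

The answer to a query about a name $v$ depends only on the selected clusters within distance $O(R)$ of $v$ in $\mathcal N$. Whether a vertex is a leader, and which cluster it selects, depends only on its neighbourhood of radius $2R$. Degrees are at most $3$, so we can read all these neighbourhoods with $O(1)$ queries. We then apply Lemma 4.8 to the $O(1)$ clusters concerned. If $v$ is not a vertex of $\mathcal N$, it is not a vertex of the new network either. ∎

**Lemma 5.2.** *If a basic network $\mathcal N$ has $N\ge4000$ vertices, then for some seed $\xi$ the network $\mathsf{Shrink}(\mathcal N,\xi)$ has at most $(1-p/4)N$ vertices.*

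*Proof.* Let $S$ consist of $s$, $t$ and the set given by Lemma 2.2. Then $|S|\le N/2000+2\le N/1000$.

The components $K$ left by removing $S$ are connected clusters with at most $R$ vertices, and $\sum_K b(K)\le3|S|$. Those that are not good contain at most $144\cdot3|S|$ vertices in total. So at most $433|S|<N/2$ vertices lie in no good cluster.

Let $v$ lie in a good cluster, and choose the seed at random. By pairwise independence and the union bound, $v$ is a leader with probability at least $p-\Delta p^2\ge p/2$. Hence some seed gives at least $pN/4$ leaders. Compressing the cluster of each leader removes at least one vertex. ∎

**Theorem 5.3.** *$\mathsf{ChainReach}$ computes the answer of $\mathcal N_0$. It uses $O(w^2)$ space, $2^{O(w)}$ time and $2^{O(w)}$ queries to $\mathcal N_0$.*

*Proof.* There are at most $2^w$ vertices at the start. By Lemma 5.2, the loop in line 2 stops after $L=O(w)$ rounds. By Lemma 5.1, every $\mathcal N_i$ has the same answer as $\mathcal N_0$.

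The constants in Lemma 5.1 do not depend on the round. So all sizes are at most $2^{O(L)}=2^{O(w)}$, and every value has $O(w)$ bits.

In line 4, a nonzero $\rho(v)$ is always a value reachable from $(s,1)$. When that loop stops, the set $\{(v,x):1\le x\le\rho(v)\}$ contains $(s,1)$ and is closed under all arcs. It is therefore exactly the reachable set, and line 5 is correct.

Let $c\ge2$ be a constant that bounds the number of queries in Lemma 5.1. A query to $\mathcal N_i$ creates a recursion tree of depth $i$ with $O(c^i)=2^{O(w)}$ nodes. Each node takes $\mathrm{poly}(w)$ time and $O(w)$ space.

Each round of line 2 tries $2^{O(w)}$ seeds and queries $2^w$ names for each. Line 4 makes $2^{O(w)}$ updates, since every update increases one of at most $4000$ numbers, each bounded by $2^{O(w)}$. The total time is thus $2^{O(w)}$.

At any moment the work tape holds at most $L+1$ seeds, at most $L+1$ recursion frames, and $O(1)$ further numbers. Each of these takes $O(w)$ bits, for a total of $O(w^2)$. ∎

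## 6 Solving grid and planar digraphs

*Proof of Theorem 1.1.* Apply Lemma 2.1 to obtain $G'$, $s'$ and $t'$. Delete any isolated vertices other than $s'$ and $t'$. Inside the common face of $s'$ and $t'$, draw a new directed path
$$t'\to t\to s\to s'$$
through two new vertices, which we call $t$ and $s$. Then $s$ reaches $t$ if and only if $s'$ reaches $t'$ in $G'$.

Regard $s$ and $t$ as chains of size $1$, every other vertex as a hub, and every edge as a wire with the map $1\mapsto1$. This is a chain network whose answer is the one we want. Replace each hub by a directed cycle of chains, as in Lemma 3.4.

The result is a basic network $\mathcal N_0$ with polynomially many vertices, all of size $1$. It is computable from the input in logarithmic space. So its vertices can be named with $w=O(\log n)$ bits, and each query to it can be answered by recomputation in $O(\log n)$ space and polynomial time. Theorem 5.3 now gives polynomial time and $O(\log^2 n)$ space. ∎

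The same recomputation argument carries the bound across any logspace reduction. Kynčl and Vyskočil reduce reachability in digraphs embedded on a fixed surface to planar reachability in logarithmic space [15]. Thierauf and Wagner do the same for $K_{3,3}$-minor-free digraphs and for $K_5$-minor-free digraphs [23].

**Corollary 6.1.** *Reachability can be decided in polynomial time and $O(\log^2 n)$ space in digraphs given with an embedding on a fixed surface, in $K_{3,3}$-minor-free digraphs, and in $K_5$-minor-free digraphs.*

## 7 Conclusion

On grid and planar digraphs, Savitch's space bound can be achieved in polynomial time. One consequence is that planar reachability is not $\mathsf{NL}$-complete under logspace reductions unless $\mathsf{NL}\subseteq\mathsf{SC}$.

The degree of the polynomial in our running time is very large, and we have not tried to reduce it. Our algorithm keeps $O(\log n)$ bits for each of $O(\log n)$ rounds, and we do not know how to use $o(\log^2 n)$ space. The method also depends on an embedding, both in the ordering condition and in the count (2). It would be interesting to know whether the same bounds hold for every class of digraphs with an excluded minor.

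## References

1. E. Allender, D. A. Mix Barrington, T. Chakraborty, S. Datta, S. Roy. Planar and grid graph reachability problems. *Theory Comput. Syst.* 45(4), 2009.
2. E. Allender, S. Datta, S. Roy. The directed planar reachability problem. *FSTTCS*, 2005.
3. E. Allender, M. Mahajan. The complexity of planarity testing. *Inform. Comput.* 189(1), 2004.
4. T. Asano, B. Doerr. Memory-constrained algorithms for shortest path problem. *CCCG*, 2011.
5. T. Asano, D. Kirkpatrick, K. Nakagawa, O. Watanabe. $\tilde O(\sqrt n)$-space and polynomial-time algorithm for planar directed graph reachability. *MFCS*, 2014.
6. R. Ashida, K. Nakagawa. $\tilde O(n^{1/3})$-space algorithm for the grid graph reachability problem. *SoCG*, 2018.
7. G. Barnes, J. F. Buss, W. L. Ruzzo, B. Schieber. A sublinear space, polynomial time algorithm for directed $s$-$t$ connectivity. *SIAM J. Comput.* 27(5), 1998.
8. D. Chakraborty, A. Pavan, R. Tewari, N. V. Vinodchandran, L. F. Yang. New time-space upperbounds for directed reachability in high-genus and $H$-minor-free graphs. *FSTTCS*, 2014.
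9. D. Chakraborty, R. Tewari. An $O(n^\epsilon)$ space and polynomial time algorithm for reachability in directed layered planar graphs. *ACM Trans. Comput. Theory* 9(4), 2017.
10. L. Glass. A combinatorial analog of the Poincaré index theorem. *J. Combin. Theory Ser. B* 15, 1973.
11. G. Goranci, M. Henzinger, P. Peng. Improved guarantees for vertex sparsification in planar graphs. *SIAM J. Discrete Math.* 34(1), 2020.
12. T. Imai, K. Nakagawa, A. Pavan, N. V. Vinodchandran, O. Watanabe. An $O(n^{1/2+\epsilon})$-space and polynomial-time algorithm for directed planar reachability. *CCC*, 2013.
13. R. Jain, R. Tewari. On solving reachability in grid digraphs using a pseudoseparator. *Theory of Computing* 19(2), 2023.
14. A. Karczmarz, M. Włodarczyk. Breaking two barriers for dynamic planar reachability. arXiv:2610.13473, 2026.
15. J. Kynčl, T. Vyskočil. Logspace reduction of directed reachability for bounded genus graphs to the planar case. *ACM Trans. Comput. Theory* 1(3), 2010.
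16. R. J. Lipton, R. E. Tarjan. Applications of a planar separator theorem. *SIAM J. Comput.* 9(3), 1980.
17. M. Luby. A simple parallel algorithm for the maximal independent set problem. *SIAM J. Comput.* 15(4), 1986.
18. N. Nisan. $\mathsf{RL}\subseteq\mathsf{SC}$. *Comput. Complexity* 4, 1994.
19. O. Reingold. Undirected connectivity in log-space. *J. ACM* 55(4), 2008.
20. W. J. Savitch. Relationships between nondeterministic and deterministic tape complexities. *J. Comput. System Sci.* 4(2), 1970.
21. D. Stolee, N. V. Vinodchandran. Space-efficient algorithms for reachability in surface-embedded graphs. *CCC*, 2012.
22. S. Subramanian. A fully dynamic data structure for reachability in planar digraphs. *ESA*, 1993.
23. T. Thierauf, F. Wagner. Reachability in $K_{3,3}$-free graphs and $K_5$-free graphs is in unambiguous log-space. *FCT*, 2009.
24. M. Thorup. Compact oracles for reachability and approximate distances in planar digraphs. *J. ACM* 51(6), 2004.
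25. A. Wigderson. The complexity of graph connectivity. *MFCS*, 1992.
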